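\documentclass[10pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\theoremstyle{plain}
\newtheorem{mainthm}{\textsc{Theorem}}
\newtheorem{maincor}{\textsc{Corollary}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Res}{\mathcal{R}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Existence of halfclinic orbits at degenerate equilibria\\ of Lagrangian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
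We prove that an equilibrium of a natural Lagrangian system with analytic potential is the limit of a halfclinic orbit if and only if it is not a local minimum of the potential. This answers Kozlov's question on asymptotic motions in every dimension, with no assumption that the equilibrium is isolated or nondegenerate. The orbit exists, more generally, for every smooth Legendre convex Lagrangian whose potential fails to have a minimum at finite order, under a sharp bound on the gyroscopic force. It has a limit direction and the fastest decay that the energy allows. In particular, the converse of the Lagrange--Dirichlet theorem holds for all smooth potentials of finite multiplicity. The proof builds a formal solution by repeated minimisation in the field of Hahn series.
\end{abstract}

\section{Introduction, description of the problem and main results}

A halfclinic orbit is a motion that tends to an equilibrium in one direction of time. Hu, Portaluri, Wu and Xing \cite{HPWX20} compute the Morse index of such an orbit when the limiting linear system is hyperbolic. Hyperbolicity plays two roles in their theory. It makes the second variation Fredholm, and it provides the orbits, through the stable manifold theorem. At a degenerate equilibrium the second role is lost as well, and the first question is whether there is any halfclinic orbit at all.

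This question is a strong form of the inversion problem for the Lagrange--Dirichlet theorem. Conservation of energy excludes halfclinic orbits at a local minimum of the potential $V$. At any other equilibrium, an orbit issuing from it would prove instability. Lyapunov found one when the Hessian of $V$ has a negative eigenvalue, and Bolotin and Kozlov \cite{BK80} found one at a strict local maximum by minimising the action. Kozlov and Palamodov \cite{KP82} treated the case in which the first nonzero homogeneous form of $V$ takes a negative value. Kozlov \cite{Koz86} allowed a semidefinite quadratic part in front of that form, and asked whether an asymptotic motion exists at every equilibrium that is not a minimum of an analytic potential. The book \cite{KF13} describes this programme.

Let us compare our results with the closest ones. Palamodov \cite{Pal95,Pal20} established instability at analytic equilibria that are not minima, by building a Chetaev function from a resolution of singularities. Such a function gives a motion that stays near the equilibrium in backward time. If the critical point is isolated this motion is asymptotic to it, but otherwise it may approach other equilibria. With two degrees of freedom, asymptotic motions were obtained by Brunella \cite{Bru98} for analytic potentials, and by Garcia and Tal \cite{GT03} for smooth potentials having a jet that shows the absence of a minimum. In higher dimension, as far as we know, the existence of an asymptotic motion at an arbitrary analytic equilibrium that is not a minimum has remained open. For smooth potentials under the jet condition, even instability appears to have been open. Theorem~\ref{thm:main} settles both questions. Its proof is independent of Palamodov's and uses no resolution of singularities.

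We do not treat non-strict minima. They have no halfclinic orbits, and their instability is a different problem; see \cite{BMP21}.

\subsection{Description of the problem and main results}

Let $L(q,v)$ be a $C^\infty$ Lagrangian defined near $(0,0)\in T\R^n$. We assume:
\begin{itemize}
\item[\bf(L1)] $L(0,0)=0$, $\partial_qL(0,0)=0$, and $D^2_{vv}L(0,0)$ is positive definite.
\end{itemize}
We use linear coordinates in which $D^2_{vv}L(0,0)=I$, and write
\[
L(q,v)=T(q,v)+A(q)\cdot v-V(q),\qquad V(q):=-L(q,0),\quad A(q):=\partial_vL(q,0).
\]
Thus $T=\frac12|v|^2+O(|q||v|^2+|v|^3)$. The two-form $B:=dA$ is the gyroscopic force, and $E:=v\cdot\partial_vT-T+V$ is the energy. For natural systems $B=0$.

\begin{defn}
A \emph{future halfclinic orbit} is a nonconstant solution $u:[0,+\infty)\to\R^n$ of the Euler--Lagrange equation such that $(u(t),\dot u(t))\to(0,0)$ as $t\to+\infty$. \emph{Past halfclinic orbits} are defined in the same way on $(-\infty,0]$.
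\end{defn}

The next hypothesis says that $V$ fails to have a minimum at finite order.
\begin{itemize}
\item[\bf(N)] There are $k>0$ and points $q_j\to0$, $q_j\ne0$, with $V(q_j)\le-|q_j|^k$.
\end{itemize}
By Lemma~\ref{lem:depth} below, it implies that
\begin{equation}\label{eq:depth}
\min_{|q|\le\rho}V=-c\rho^{\mu}\,(1+o(1))\qquad(\rho\to0)
\end{equation}
for some $c>0$ and some rational $\mu\ge2$. Our last hypothesis is
\begin{itemize}
\item[\bf(G)] $B(q)=o(|q|^{\mu/2-1})$ as $q\to0$.
\end{itemize}

\begin{mainthm}\label{thm:main}
Assume {\rm(L1)}, {\rm(N)} and {\rm(G)}. Then there are a future and a past halfclinic orbit. In particular the equilibrium is Lyapunov unstable.

The future orbit $u$ can be chosen as follows. In suitable orthonormal coordinates its image is an arc $\{(r,rz(r)):0<r\le r_0\}$, where $z(0)=0$ and $z$ is a $C^\infty$ function of $r^{1/d}$ for some integer $d\geq1$. Moreover
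\begin{equation}\label{eq:rate}
\frac{d}{dt}|u|=-\sqrt{2c}\,|u|^{\mu/2}\,(1+o(1))\qquad(t\to+\infty).
\end{equation}
\end{mainthm}

If $\mu>2$, then \eqref{eq:rate} gives $|u(t)|\sim\bigl((\frac\mu2-1)\sqrt{2c}\,t\bigr)^{-2/(\mu-2)}$. Every halfclinic orbit has zero energy, so by \eqref{eq:depth} none can decay faster to leading order. Section~\ref{sec:examples} shows that (N) cannot be replaced by the mere absence of a minimum, and that $o$ cannot be replaced by $O$ in (G).

\begin{maincor}\label{cor:analytic}
Assume {\rm(L1)}, let $B=0$, and let $V$ be real analytic. A halfclinic orbit exists if and only if $0$ is not a local minimum of $V$.
\end{maincor}

The critical point $0$ has \emph{finite multiplicity} if the partial derivatives of $V$ generate an ideal of finite codimension in the ring of smooth germs. This excludes only a set of germs of infinite codimension.

\begin{maincor}\label{cor:smooth}
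Assume {\rm(L1)}, let $B=0$, and let $0$ be a critical point of finite multiplicity of the smooth potential $V$. The following are equivalent:
\begin{itemize}
\item[\rm(i)] the equilibrium is Lyapunov stable;
\item[\rm(ii)] $0$ is a strict local minimum of $V$;
\item[\rm(iii)] there is no halfclinic orbit.
\end{itemize}
\end{maincor}

\paragraph{Idea of the proof.}
As in \cite{Koz86}, we look for a formal solution and then apply a theorem of Kuznetsov and Malgrange. The difficulty is that $\{V<0\}$ may be a thin, curved and singular horn, so that no homogeneous truncation describes the motion. We start from a curve of minima of $V$ on small balls; curves of this kind are a familiar tool for gradient flows \cite{Mou97}. On a correction of order $\beta$, the inertial terms act at leading order as multiplication by
\[
\chi(\beta):=(\beta+1)\bigl(\beta+\tfrac\mu2\bigr).
\]
We therefore choose the correction by minimising the tilted potential plus a quadratic penalty with coefficient $\chi(\beta)$. This is a proximal step in the sense of Moreau \cite{Mor65}. Since $\chi$ is increasing, each step is strictly more coercive than the earlier ones, whatever the degeneracy of $V$. The orders of the corrections might accumulate, so we work with Hahn series and iterate transfinitely. We then show that the resulting exact solution has no accumulating exponents.

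\subsection*{Notation}
\begin{itemize}
\item $\K=\R((r^{\Q}))$ is the ordered field of Hahn series (Appendix~\ref{app:facts}), and $\ord x$ is the least exponent of $x$, with $\ord0=+\infty$. The order of a vector or matrix is the least order of its entries.
\item For series, $x=O(y)$ means $\ord x\ge\ord y$, and $x=o(y)$ means that $\ord x>\ord y$ or $x=0$. We put $\m:=\{x\in\K:x=o(1)\}$.
\item $\theta:=r\,d/dr$. This operator multiplies $r^\beta$ by $\beta$, so it never lowers orders.
\item $\nabla$ is the gradient in $z\in\R^{n-1}$. We take $n\geq2$, the case $n=1$ being immediate from conservation of energy.
\end{itemize}

\section{The zero energy equation}

\subsection{The deepest direction}

Let $V_M$ be the Taylor polynomial of $V$ of degree $M$. Once $c$ and $\mu$ are known, we put $\varepsilon:=\sqrt{2c}\,r^{\mu/2}$.

\begin{lem}\label{lem:depth}
Under {\rm(L1)} and {\rm(N)}, formula \eqref{eq:depth} holds with $c>0$ and a rational $\mu\geq2$. Moreover, for each $M\ge k$ there are orthonormal coordinates $q=(r,y)\in\R\times\R^{n-1}$, constants $\delta,C>0$ and a semialgebraic germ $z_0(r)=O(r^\delta)$ such that, for small $r>0$,
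\begin{align}
\varepsilon^{-2}V_M(r,rz_0(r))&=-\tfrac12+O(r^\delta),\label{eq:z0}\\
\varepsilon^{-2}V_M(r,rz)&\ge-\tfrac12(1+|z|^2)^{\mu/2}-Cr^\delta\qquad\text{for all }|z|\le1.\label{eq:lower}
\end{align}
\end{lem}

\begin{proof}
The function $m_M(\rho):=\min_{|q|\le\rho}V_M$ is semialgebraic, and it differs from $\min_{|q|\le\rho}V$ by $O(\rho^{M+1})$. By (N), its Puiseux expansion has the form
\[
m_M(\rho)=-c\rho^\mu(1+O(\rho^\delta)),\qquad c>0,\quad\mu\le k\leq M.
\]
This proves \eqref{eq:depth}, so $c$ and $\mu$ do not depend on $M$. We have $\mu\ge2$ because $dV(0)=0$. The inequality $V_M(q)\ge m_M(|q|)$ gives \eqref{eq:lower} in any orthonormal coordinates.

Choose minimisers $q(\rho)$ semialgebraically. The same inequality forces $|q(\rho)|\sim\rho$. After decreasing $\delta$, we have $q(\rho)=\rho e+O(\rho^{1+\delta})$ with $|e|=1$. Take $e$ as the first basis vector and parametrise this arc by its first coordinate $r$. This gives $z_0$ and \eqref{eq:z0}.
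\end{proof}

From now on we fix an integer $M\ge\max\{k,2\mu+1\}$ and these coordinates. By (G), the Taylor series of $B$ has order $\kappa>\mu/2-1$, possibly $\kappa=\infty$. We decrease $\delta$ so that $\delta\le\min\{1,\kappa+1-\mu/2\}$.

\subsection{The radius as independent variable}

Consider an arc $q=(r,rz(r))$, traversed with $\dot r=-\varepsilon\sigma(r)$. Its velocity is $-\varepsilon\xi$, where
\[
\xi=\sigma w,\qquad w:=(1,(\theta+1)z).
\]
Write $\xi=(\xi_1,\eta)\in\R\times\R^{n-1}$ and define
\[
W(z):=\frac{V(r,rz)}{\varepsilon^{2}},\qquad
K(z,\xi):=\frac{T((r,rz),-\varepsilon\xi)}{\varepsilon^{2}},\qquad
b(z,\xi):=\frac r\varepsilon\,B_{(r,rz)}(\xi,\partial_y).
\]
All three depend on $r$. Since $\varepsilon=O(r)$, we have
\begin{equation}\label{eq:small}
K-\tfrac12|\xi|^2=O(r),\qquad b=O(r^\delta),\qquad W=O(r^{-\mu}),
\end{equation}
and the same bounds hold for all derivatives in $z$ and $\xi$. Consider the system
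\begin{align}
\xi\cdot K_\xi-K+W&=0,\label{eq:E0}\\
\nabla W+\F&=0,\qquad\text{where}\quad\F:=\sigma\bigl(\theta+\tfrac\mu2\bigr)K_\eta-K_z-b.\label{eq:E1}
\end{align}
Here $\theta$ is the total derivative along the arc.

\begin{lem}\label{lem:reduced}
If $z$ and $\sigma>0$ solve \eqref{eq:E0} and \eqref{eq:E1} on an interval of positive $r$, then the corresponding motion solves the Euler--Lagrange equation with zero energy.
\end{lem}

\begin{proof}
The left side of \eqref{eq:E0} is $E/\varepsilon^2$. The $y$-components of the Euler--Lagrange expression are
\[
\frac d{dt}\partial_{v_y}T-\partial_yT+B(\dot q,\partial_y)+\partial_yV .
\]
We have $\partial_{v_y}T=-\varepsilon K_\eta$ and $\frac d{dt}=-\frac{\varepsilon\sigma}r\theta$. Hence this expression is $\varepsilon^2/r$ times the left side of \eqref{eq:E1}. The pairing of the full Euler--Lagrange expression with $\dot q$ is $dE/dt=0$. Since $\dot r\neq0$, its first component vanishes too.
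\end{proof}

\subsection{The formal equation}

We use \eqref{eq:E0} and \eqref{eq:E1} in two formal settings.
\begin{itemize}
\item[\bf(P)] $V$, $T$ and $B$ are replaced by their Taylor polynomials of degree $M$, and $z\in\m^{n-1}$.
\item[\bf(F)] $V$, $T$ and $B$ are replaced by their full Taylor series, and $z\in s\R[[s]]^{n-1}$. Here $s=r^{1/d}$ and $d\mu/2\in\Z$.
\end{itemize}
The bounds \eqref{eq:small} hold in both. Call $z$ \emph{admissible} if $W(z)=-\frac12+o(1)$. In that case \eqref{eq:E0} reads $\frac12\sigma^2|w|^2=-W(z)+O(r)$. By Hensel's lemma it has a unique solution $\sigma=1+o(1)$, and this root is simple. Substituting it in \eqref{eq:E1} defines $\F[z]$ and the \emph{residual}
\[
\Res[z]:=\nabla W(z)+\F[z].
\]

\begin{lem}\label{lem:diff}
In either setting, let $z$ and $\tilde z=z+\zeta$ be admissible. Then $\F[z]=O(z)+O(r^\delta)$, and
\begin{equation}\label{eq:diff}
\F[\tilde z]-\F[z]=\chi(\theta)\zeta+o(\zeta)+o\bigl(W(\tilde z)-W(z)\bigr).
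\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:small}, $K_\eta=\sigma(\theta+1)z+O(r)$. This gives the first claim.

Put $\Delta:=|\zeta|+|W(\tilde z)-W(z)|$. The $\sigma$-derivative of the left side of \eqref{eq:E0} is $1+o(1)$. Subtracting the two copies of that equation gives $\tilde\sigma-\sigma=O(\Delta)$. As $z=o(1)$, it follows that $K_\eta$ changes by $(\theta+1)\zeta+o(\Delta)$. Since $K_\eta=o(1)$ and $\sigma=1+o(1)$, the term $\sigma(\theta+\frac\mu2)K_\eta$ changes by $\chi(\theta)\zeta+o(\Delta)$. Finally, $K_z$ and $b$ change by $O(r^\delta\Delta)$.
\end{proof}

Together with \eqref{eq:small}, this gives a crude continuity estimate. If $z$ is admissible and $\ord\zeta>\mu$, then $z+\zeta$ is admissible, and
\begin{equation}\label{eq:crude}
\Res[z+\zeta]-\Res[z]=O(r^{-\mu}\zeta),\qquad\nabla^2W(z+\zeta)-\nabla^2W(z)=o(1).
\end{equation}

\section{A formal solution by minimisation}

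Throughout this section we work in setting (P). Thus $W$ is a polynomial in $z$ with coefficients in the real closed field $\K$. By Tarski's principle, \eqref{eq:z0} and \eqref{eq:lower} hold in $\K$, with $z_0$ replaced by its Puiseux series. Consequently, for each real $\lambda>\mu/2=\chi(0)$ there are real numbers $a,\rho>0$ such that
\begin{equation}\label{eq:coercive}
W(x)+\tfrac\lambda2|x|^2\ge-\tfrac12+a|x|^2-Cr^\delta\qquad\text{for all }x\in\K^{n-1},\ |x|\le\rho.
\end{equation}

\subsection{Supported points}

\begin{defn}
Let $\lambda\in\R$. An admissible $z$ is \emph{$\lambda$-supported} if $\nabla W(z)=o(1)$ and
\begin{equation}\label{eq:support}
W(x)\ge W(z)+\langle\nabla W(z),x-z\rangle-\tfrac\lambda2|x-z|^2\qquad\text{for all }x\in\m^{n-1}.
\end{equation}
It is \emph{supported} if this holds for some real $\lambda$.
\end{defn}

Let $z$ and $\tilde z$ be supported. Applying \eqref{eq:support} at each of them gives $W(\tilde z)-W(z)=O(\tilde z-z)$. Hence \eqref{eq:diff} becomes
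\begin{equation}\label{eq:diffsupp}
\F[\tilde z]-\F[z]=\chi(\theta)(\tilde z-z)+o(\tilde z-z).
\end{equation}

\begin{lem}\label{lem:prox}
Let $\lambda>\mu/2$ be real and let $x_0,f\in\m^{n-1}$. The function
\[
\Phi(x):=W(x)+\langle f,x-x_0\rangle+\tfrac\lambda2|x-x_0|^2
\]
attains its minimum on $\m^{n-1}$. Every minimiser $x_*$ has the following properties.
\begin{itemize}
\item[\rm(a)] $x_*$ is $\lambda$-supported, and $\nabla W(x_*)=-f-\lambda(x_*-x_0)$.
\item[\rm(b)] If $z$ is $\lambda'$-supported with $\lambda'<\lambda$, then
\[
x_*-z=O\bigl(\nabla W(z)+f+\lambda(z-x_0)\bigr).
\]
\end{itemize}
\end{lem}

\begin{proof}
By Tarski's principle, $\Phi$ attains its minimum on the ball $|x|\le\rho$ of $\K^{n-1}$. We have $\Phi(z_0)=-\frac12+o(1)$. On the other hand, \eqref{eq:coercive} gives $\Phi(x)\ge-\frac12+a|x|^2+o(1)$ on that ball. So the minimum is attained in $\m^{n-1}$, at admissible points.

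At such a point $\nabla\Phi(x_*)=0$, which is the formula in (a). The inequality $\Phi(x)\ge\Phi(x_*)$ is then \eqref{eq:support} at $x_*$.

For (b), use \eqref{eq:support} at $z$:
\[
0\ge\Phi(x_*)-\Phi(z)\ge\langle\nabla\Phi(z),x_*-z\rangle+\tfrac{\lambda-\lambda'}2|x_*-z|^2 .
\]
Thus $|x_*-z|\le2|\nabla\Phi(z)|/(\lambda-\lambda')$, and $\lambda-\lambda'$ is a positive real number.
\end{proof}

For a supported $z$ and a real $\beta>0$, let $\Pi_\beta(z)$ be a minimiser in Lemma~\ref{lem:prox} with
\[
x_0=z,\qquad f=\F[z],\qquad\lambda=\chi(\beta).
\]

\begin{lem}\label{lem:gain}
Let $\tilde z=\Pi_\beta(z)$. If $\ord(\tilde z-z)\ge\beta$, then $\ord\Res[\tilde z]>\beta$.
\end{lem}

\begin{proof}
Put $\zeta=\tilde z-z$. By Lemma~\ref{lem:prox}(a) and \eqref{eq:diffsupp},
\[
\Res[\tilde z]=\F[\tilde z]-\F[z]-\chi(\beta)\zeta=\bigl(\chi(\theta)-\chi(\beta)\bigr)\zeta+o(\zeta).
\]
The operator $\chi(\theta)-\chi(\beta)$ annihilates the term of exponent $\beta$, if there is one.
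\end{proof}

\subsection{The transfinite iteration}

\begin{prop}\label{prop:hahn}
There is an admissible $z^*\in\m^{n-1}$ with $\Res[z^*]=0$ and $\nabla^2W(z^*)\ge-\chi(\mu)I+o(1)$.
\end{prop}

\begin{proof}
A \emph{stage} is a pair $(z,\beta)$ such that $\beta>0$ is real, $z$ is $\chi(\beta)$-supported, and $\ord\Res[z]>\beta$. By transfinite recursion we construct stages $(z_\alpha,\beta_\alpha)$, indexed by ordinals $\alpha\geq1$, such that
\begin{equation}\label{eq:chain}
\beta_\alpha<\beta_{\alpha'}\quad\text{and}\quad\ord(z_{\alpha'}-z_\alpha)>\beta_\alpha\qquad\text{whenever }\alpha<\alpha'.
\end{equation}

\smallskip\noindent\emph{Step 1. The first stage.}
Take $0<\beta_1<\delta/2$. Let $z_1$ be a minimiser in Lemma~\ref{lem:prox} with $x_0=f=0$ and $\lambda=\chi(\beta_1)$. Comparing $\Phi(z_0)=-\frac12+O(r^\delta)$ with \eqref{eq:coercive} gives $z_1=O(r^{\delta/2})$. Hence both $\nabla W(z_1)=-\lambda z_1$ and $\F[z_1]$ are $O(r^{\delta/2})$. So $(z_1,\beta_1)$ is a stage.

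\smallskip\noindent\emph{Step 2. Successors.}
If $\Res[z_\alpha]=0$ we stop. Otherwise put
\[
\beta_{\alpha+1}:=\ord\Res[z_\alpha]>\beta_\alpha,\qquad z_{\alpha+1}:=\Pi_{\beta_{\alpha+1}}(z_\alpha).
\]
Since $\chi(\beta_\alpha)<\chi(\beta_{\alpha+1})$, Lemma~\ref{lem:prox}(b) gives
\begin{equation}\label{eq:succ}
\ord(z_{\alpha+1}-z_\alpha)\ge\beta_{\alpha+1}.
\end{equation}
By Lemma~\ref{lem:gain} we obtain a stage, and \eqref{eq:chain} persists.

\smallskip\noindent\emph{Step 3. Limits.}
Suppose that stages have been constructed for all $\alpha$ below a limit ordinal, and put $\beta:=\sup\beta_\alpha$. If $\beta=+\infty$ we stop, so assume that $\beta$ is finite.

By \eqref{eq:chain} and \eqref{eq:diffsupp}, for each exponent less than $\beta$ the corresponding coefficients of $z_\alpha$ and of $\F[z_\alpha]$ are eventually constant. Let $x_0$ and $f$ be the series with these coefficients and with no terms of exponent $\ge\beta$. Their supports are well ordered, since every proper initial segment is. For all $\alpha$,
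\begin{equation}\label{eq:pseudo}
\ord(x_0-z_\alpha)>\beta_\alpha,\qquad\ord(f-\F[z_\alpha])>\beta_\alpha .
\end{equation}
Let $x_*$ be a minimiser in Lemma~\ref{lem:prox} for these data and $\lambda=\chi(\beta)$. The vector
\[
\nabla W(z_\alpha)+f+\lambda(z_\alpha-x_0)=\Res[z_\alpha]+(f-\F[z_\alpha])+\lambda(z_\alpha-x_0)
\]
has order greater than $\beta_\alpha$, and $\chi(\beta_\alpha)<\lambda$. By Lemma~\ref{lem:prox}(b), $\ord(x_*-z_\alpha)>\beta_\alpha$ for all $\alpha$.

By \eqref{eq:diffsupp}, the pair $(x_*,\F[x_*])$ therefore satisfies \eqref{eq:pseudo} in place of $(x_0,f)$. The same argument then shows that $z:=\Pi_\beta(x_*)$ satisfies $\ord(z-z_\alpha)>\beta_\alpha$ for all $\alpha$. In particular $\ord(z-x_*)\ge\beta$. By Lemma~\ref{lem:gain}, $(z,\beta)$ is a stage, and it extends \eqref{eq:chain}.

\smallskip\noindent\emph{Step 4. Conclusion.}
A strictly increasing well-ordered family of real numbers is countable, so the recursion stops. If it stops in Step 2, let $z^*$ be the last $z_\alpha$. If it stops in Step 3, then $\beta_\alpha\to+\infty$, and there is $z^*$ with $\ord(z^*-z_\alpha)>\beta_\alpha$ for all $\alpha$. By \eqref{eq:crude}, $z^*$ is admissible and $\Res[z^*]=0$.

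Let $\alpha$ be the first index with $\ord\Res[z_\alpha]>\mu$. By the way the $\beta_\alpha$ were defined, $\beta_\alpha\le\mu$. Letting $x\to z_\alpha$ in \eqref{eq:support} gives $\nabla^2W(z_\alpha)\ge-\chi(\mu)I$. By \eqref{eq:succ} and \eqref{eq:chain}, $\ord(z^*-z_\alpha)>\mu$. The bound on $\nabla^2W(z^*)$ now follows from \eqref{eq:crude}.
\end{proof}

\subsection{The exponents do not accumulate}

\begin{prop}\label{prop:discrete}
The series $z^*$ has only finitely many exponents below any given bound.
\end{prop}

\begin{proof}
Let $\K_0=\R(r^{1/d_0})$, where $d_0\mu/2\in\Z$, and let $\mathbb F\subset\K$ be the field $\K_0(z^*,\theta z^*,\sigma)$. By \eqref{eq:E0}, $\sigma$ is algebraic over $\K_0(z^*,\theta z^*)$. So $\mathbb F$ has transcendence degree at most $2n-2$ over $\K_0$.

Apply $\theta$ to \eqref{eq:E0}. This expresses $\theta\sigma$ as an affine function of $\theta^2z^*$ with coefficients in $\mathbb F$. By \eqref{eq:small}, its linear part is $o(1)$. After this substitution, \eqref{eq:E1} is an affine equation for $\theta^2z^*$ over $\mathbb F$ with matrix $I+o(1)$. Hence $\theta^2z^*$ and $\theta\sigma$ have entries in $\mathbb F$, and $\theta\mathbb F\subset\mathbb F$.

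Thus, for each component $x$ of $z^*$, the elements $x,\theta x,\dots,\theta^{2n-2}x$ are algebraically dependent over $\K_0$. Lemma~\ref{lem:exponents} applies.
\end{proof}

\section{Proof of the main results}

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection*{Step 1: A finite approximate solution}

Let $\bar z$ be the sum of the terms of $z^*$ with exponent at most $2\mu+2$. By Proposition~\ref{prop:discrete} this is a finite sum. Choose a common denominator $d$ of its exponents and of $\mu/2$, and put $s=r^{1/d}$.

By \eqref{eq:crude}, $\bar z$ is admissible and satisfies
\begin{equation}\label{eq:start}
\ord\Res[z]\ge\mu+2,\qquad\nabla^2W(z)\ge-\chi(\mu)I+o(1).
\end{equation}
Passing from (P) to (F) changes $W$, $K$, $b$ and their derivatives by $O(r^{M+1-\mu})$. It therefore changes $\sigma$ and $\Res$ by the same order. Since $M+1-\mu\geq\mu+2$, the series $\bar z$ is admissible and satisfies \eqref{eq:start} in setting (F) as well.

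\subsubsection*{Step 2: A formal solution for the full Lagrangian}

We now work in (F). Let $z$ be admissible and satisfy \eqref{eq:start}, and suppose that $\gamma:=\ord\Res[z]$ is finite. Since $\chi(\gamma)\ge\chi(\mu+2)>\chi(\mu)+2$, we have $\nabla^2W(z)+\chi(\gamma)I\ge I$ over the ordered field $\R((s))$. Hence
\[
\zeta:=-\bigl(\nabla^2W(z)+\chi(\gamma)I\bigr)^{-1}\Res[z]
\]
satisfies $|\zeta|\le|\Res[z]|$. In particular $\ord\zeta\ge\gamma>\mu$.

We have $\nabla W(z)=\Res[z]-\F[z]=o(1)$. So Taylor's formula and \eqref{eq:small} give
\[
W(z+\zeta)-W(z)=O(\zeta),\qquad\nabla W(z+\zeta)=\nabla W(z)+\nabla^2W(z)\zeta+o(\zeta).
\]
By Lemma~\ref{lem:diff},
\[
\Res[z+\zeta]=\bigl(\chi(\theta)-\chi(\gamma)\bigr)\zeta+o(\zeta),
\]
and the right side has order at least $\gamma+1/d$. By \eqref{eq:crude}, $z+\zeta$ is again admissible and satisfies \eqref{eq:start}.

Starting from $\bar z$, this iteration stops or converges in $\R[[s]]^{n-1}$. It yields an admissible $\hat z$ with $\Res[\hat z]=0$.

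\subsubsection*{Step 3: A true solution}

Fix an integer $\ell>d\mu$, and write $\hat z=p(s)+s^\ell\hat h(s)$ with $p$ a polynomial of degree less than $\ell$. Return to the smooth functions $V,T,B$ and substitute
\[
r=s^d,\qquad z=p(s)+s^\ell h,\qquad\theta=\frac sd\frac d{ds}.
\]
The function $V(r,rz)$ is smooth in $(s,h)$ and equals $-cs^{d\mu}+O(s^{d\mu+1})$, locally uniformly in $h$. Hence $W$ is smooth in $(s,h)$ and equals $-\frac12$ at $s=0$. The functions $K$ and $b$ are smooth in $(s,z,\xi)$, because $T$ vanishes to second order in $v$ and $B$ satisfies (G). By the implicit function theorem, \eqref{eq:E0} defines a smooth function $\sigma(s,h,\theta h)$ equal to $1$ at $s=0$.

As in the proof of Proposition~\ref{prop:discrete}, $\F$ is affine in $\theta^2h$. Its coefficients are smooth, and its matrix is $s^\ell$ times a smooth matrix equal to $I$ at $s=0$. Also $\nabla W=s^{-\ell}\partial_hW$. Therefore \eqref{eq:E1} takes the form
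\[
s^{2\ell}\,\theta^2h=\Psi(s,h,\theta h),
\]
with $\Psi$ smooth near $(0,\hat h(0),0)$. For $X=(h,\theta h)$ this is a system $s^{2\ell+1}dX/ds=G(s,X)$ with $G$ smooth. It has the formal solution $(\hat h,\theta\hat h)$. By Theorem~\ref{thm:KM} it has a smooth solution with this Taylor series.

\subsubsection*{Step 4: Conclusion}

We have obtained a solution of \eqref{eq:E0} and \eqref{eq:E1} on an interval $(0,r_0]$. It is smooth in $s$, and $z\to0$, $\theta z\to0$, $\sigma\to1$ as $r\to0$. By Lemma~\ref{lem:reduced}, the equation $\dot r=-\sqrt{2c}\,r^{\mu/2}\sigma$ turns the arc $(r,rz(r))$ into a solution $u$ of the Euler--Lagrange equation. Since $\mu\ge2$, this solution is defined for all $t\geq0$. It satisfies $(u,\dot u)\to(0,0)$ and \eqref{eq:rate}.

The Lagrangian $L(q,-v)$ satisfies the same hypotheses. Reversing time along its future halfclinic orbit gives a past halfclinic orbit of $L$. This orbit passes arbitrarily close to the equilibrium and later reaches a fixed distance from it, so the equilibrium is unstable.\qed

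\subsection{Proof of Corollaries~\ref{cor:analytic} and~\ref{cor:smooth}}

A halfclinic orbit has zero energy, and $v\cdot\partial_vT-T>0$ for small $q$ and small $v\neq0$. So there is no such orbit if $0$ is a local minimum of $V$. If $V$ is analytic and $0$ is not a local minimum, the curve selection lemma gives an analytic arc issuing from $0$ on which $V<0$. Along this arc $V$ vanishes to finite order, so (N) holds. Condition (G) is trivial, and Corollary~\ref{cor:analytic} follows.

In Corollary~\ref{cor:smooth}, condition (ii) implies (i) by the Lagrange--Dirichlet theorem, and it implies (iii) by the remark above. Suppose that (ii) fails. By Tougeron's finite determinacy theorem \cite{Tou68}, a smooth change of coordinates turns $V$ into a polynomial with an isolated critical point. A non-strict minimum is never an isolated critical point, so $0$ is not a local minimum. Hence (N) holds for the polynomial, and therefore for $V$. By Theorem~\ref{thm:main}, both (i) and (iii) fail.\qed

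\section{Some examples}\label{sec:examples}

\subsection{A curved valley next to a curve of equilibria}

On $\R^3$ consider
\[
V=(q_2-q_1^2)^2(q_2-2q_1^2)(q_2-3q_1^2)+q_3^2(q_3-q_1q_2)^2 .
\]
The first nonzero form is $q_2^4+q_3^4\ge0$, so the criterion of \cite{KP82} does not apply. The parabola $q_2=q_1^2$, $q_3=0$ consists of equilibria. The set $\{V<0\}$ lies in the horn $2q_1^2<q_2<3q_1^2$. Formula \eqref{eq:depth} holds with
\[
\mu=8,\qquad c=\max_{2\le\tau\le3}(\tau-1)^2(\tau-2)(3-\tau).
\]
Theorem~\ref{thm:main} gives a halfclinic orbit with $|u(t)|\sim(3\sqrt{2c}\,t)^{-1/3}$. The same holds for any kinetic energy that is Euclidean at the origin, after any smooth perturbation $O(|q|^9)$ of $V$, and in the presence of any gyroscopic force $O(|q|^4)$.

\subsection{Infinite Morse index}

Let $L=\frac12|v|^2+q_1^4-\frac12q_2^2$. Every halfclinic orbit has $q_2\equiv0$. On variations $\phi$ of $q_2$, its second variation is $\int_0^\infty(\dot\phi^2-\phi^2)\,dt$, which has infinite Morse index. Thus, in contrast with the hyperbolic setting of \cite{HPWX20}, the orbits of Theorem~\ref{thm:main} cannot in general be found as minimisers of the action, or as critical points of finite index.

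\subsection{Sharpness of the hypotheses}

The smooth potential $V(q)=e^{-1/q^2}\cos(1/q)$ on $\R$ has no minimum at $0$, but it violates (N). It is positive at points arbitrarily close to $0$ on both sides. Hence the equilibrium is stable and has no halfclinic orbit.

For (G), take an even integer $\kappa\ge0$ and
\[
L=\tfrac12|v|^2+a|q|^\kappa(q_1v_2-q_2v_1)+|q|^{2\kappa+2}\qquad\text{on }T\R^2 .
\]
Here $\mu=2\kappa+2$ and $B=O(|q|^{\mu/2-1})$. Use polar coordinates $(\rho,\varphi)$. Along a halfclinic orbit, the first integral $\rho^2\dot\varphi+a\rho^{\kappa+2}$ and the energy both vanish. This gives
\[
\dot\rho^2+(a^2-2)\rho^{2\kappa+2}=0 .
\]
So no halfclinic orbit exists when $a^2>2$.

\appendix

\section{Hahn series and smooth realisation}\label{app:facts}

The field $\K=\R((r^\Q))$ consists of the series $\sum_{\beta\in\Q}x_\beta r^\beta$ whose support is well ordered. A series is positive if its leading coefficient is. The field $\K$ is real closed and henselian, and $\theta$ is a derivation of it; see \cite{ADH17}.

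By Tarski's principle \cite{BCR98}, a first order statement about ordered fields, with real parameters, holds in $\R$ if and only if it holds in $\K$. In particular, a polynomial over $\K$ attains its minimum on a closed ball. Likewise, a semialgebraic inequality valid for all small real $r>0$ holds for the positive infinitesimal $r\in\K$.

We use the following theorem of Kuznetsov \cite{Kuz72} and Malgrange \cite{Mal74}.

\begin{thm}\label{thm:KM}
Let $N\geq1$ be an integer, and let $G$ be a $C^\infty$ map with values in $\R^m$, defined near $(0,X_0)\in\R\times\R^m$. Suppose that $\hat X\in\R[[s]]^m$, with $\hat X(0)=X_0$, is a formal solution of
\[
s^N\,\frac{dX}{ds}=G(s,X).
\]
Then this equation has a $C^\infty$ solution near $s=0$ whose Taylor series is $\hat X$.
\end{thm}

\section{Exponents of differentially algebraic series}

The next lemma is close to results of Grigoriev and Singer \cite{GS91}. The passage to a suitable partial derivative goes back to Kaplansky's treatment of pseudo-convergent sequences \cite{Kap42}. We include a proof.

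\begin{lem}\label{lem:exponents}
Let $x\in\K$. Suppose that $Q(x,\theta x,\dots,\theta^Nx)=0$ for a nonzero polynomial $Q$ with coefficients in $\R[r^{1/d}]$. Then $x$ has only finitely many exponents below any given bound.
\end{lem}

\begin{proof}
For a polynomial $S$ in $N+1$ variables, write $S[x]:=S(x,\theta x,\dots,\theta^Nx)$. Suppose that the claim fails. Then the first exponents $\beta_0<\beta_1<\cdots$ of $x$ form an infinite sequence with a finite limit $\beta_\infty$. Let $x_j$ be the sum of the first $j$ terms of $x$. Then $x-x_j$ has leading term $c_jr^{\beta_j}$ with $c_j\neq0$.

Let $\nu_i$ be the least order of $S[x]$, where $S$ runs through the partial derivatives of $Q$ of order $i$. Then $\nu_0=+\infty$, while $\nu_i$ is finite for $i=\deg Q$. The functions $\beta\mapsto\nu_i+i\beta$ have distinct slopes. Hence there is $m\ge1$ such that
\begin{equation}\label{eq:dominant}
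\nu_m+m\beta_j<\nu_i+i\beta_j\qquad\text{for all }i\ne m\text{ and all large }j.
\end{equation}
Choose a partial derivative $S$ of $Q$ of order $m-1$ such that $\ord(\partial_lS)[x]=\nu_m$ for some $l$.

Expand $S[x_j]$ by Taylor's formula at $x$. The term of degree $i$ in $x-x_j$ has order at least $\nu_{m-1+i}+i\beta_j$. By \eqref{eq:dominant}, this exceeds $\nu_m+\beta_j$ for every $i\neq1$. The linear term is
\[
-\sum_l(\partial_lS)[x]\,\theta^l(x-x_j)=-c_j\,\psi(\beta_j)\,r^{\nu_m+\beta_j}+o(r^{\nu_m+\beta_j}),
\]
where $\psi$ is a nonzero real polynomial independent of $j$. Thus $\ord S[x_j]=\nu_m+\beta_j$ for all large $j$.

All exponents of $S[x_j]$ lie in the group generated by $1/d$ and $\beta_0,\dots,\beta_{j-1}$. So, for large $j$, the number $\beta_j$ lies in the group generated by these numbers and $\nu_m$. By induction, all the $\beta_j$ lie in one finitely generated subgroup of $\Q$. Such a subgroup is discrete, which contradicts $\beta_j\to\beta_\infty$.
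\end{proof}

\end{document}
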